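\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ab}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\WW}{\mathcal W}
\newcommand{\RR}{\mathcal R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\pe}{\preccurlyeq}
\newcommand{\se}{\succcurlyeq}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Arg}{\operatorname{Arg}}

\title{On the tameness of sub-Riemannian spheres\\ near abnormal minimizers}
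\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study analytic sub-Riemannian structures of rank 2 and step at most 3. These include the Martinet, Engel and Cartan distributions with an arbitrary analytic metric. We prove that the small spheres and their cut loci have finite $C^k$ stratifications for every $k$, abnormal points included. The branches which end on the abnormal set belong to a quasianalytic Hardy field of Il'yashenko type. This proves the stratification conjectures of Bonnard and Tr\'elat and a precise version of their conjecture on the category of the sphere. The main tool is an o-minimality theorem for the passage near a slowly varying saddle.
\end{abstract}

\paragraph{Key words:} sub-Riemannian geometry, abnormal minimizers, sphere, cut locus, stratification, o-minimality, Phragm\'en--Lindel\"of principle.

\paragraph{R\'esum\'e}
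Pour toute structure sous-riemannienne analytique de rang 2 et de pas au plus 3, les petites sph\`eres et leurs lieux de coupure admettent une stratification finie. Leurs branches appartiennent \`a un corps de Hardy quasi-analytique.

\paragraph{AMS classification:} 53C17, 49J15, 03C64, 34E15.

\section{Introduction}

Let $F_1,F_2$ be independent analytic vector fields near $0\in\R^n$. They span a distribution $D$, which we endow with the metric for which they are orthonormal. The \emph{SR distance} $d(q)$ from $0$ to $q$ is the least length $\int(u_1^2+u_2^2)^{1/2}dt$ of a solution of
$$\dot q=u_1F_1(q)+u_2F_2(q)$$
joining these points. We denote by $S(0,r)$ the sphere $\{d=r\}$ and by $B$ the ball $\{d\le r_0\}$. The \emph{cut locus} is the set of end-points of the minimizers which cannot be prolonged as minimizers. Our only assumption is
\begin{quote}
(H) the brackets of $F_1,F_2$ of length at most $3$ span $\R^n$ at $0$.
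\end{quote}
It holds in the contact and Martinet cases ($n=3$), in the Engel case ($n=4$) and in the Cartan case ($n=5$). In the last three there are abnormal minimizers, and we write $\Ab$ for the part of $B$ which they cover, together with $0$.

Away from abnormal minimizers $d$ is subanalytic \cite{Ag}. The known criteria for subanalyticity of whole spheres \cite{AS,AG}, as well as the recent regularity theorem \cite{RR}, exclude abnormal minimizers of the kind met here. Indeed Martinet spheres are in general not subanalytic \cite{ABCK,Tr}. Their tameness was established when the geodesic flow is integrable: they are then log-exp \cite{ABCK,BLT}. The cut locus of the Engel group is also known \cite{ArS}.

For a general Martinet metric, Bonnard and Tr\'elat \cite[Sections 4 and 6]{BT} conjectured that the sphere and the cut locus are $C^1$-stratifiable. They also conjectured that the sphere belongs to an extension with parameters, still to be constructed, of the class used by Il'yashenko \cite{Il} in Dulac's problem. Stratifiability appears as a hypothesis in their description of the sphere near an abnormal direction. Agrachev \cite[Problem IV]{Ag2} lists the structure of these singularities among the open problems of the field.

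The aim of this article is to prove this tameness under (H), with no genericity or integrability assumption. By a \emph{$C^k$ stratification} of a set we mean a finite partition into connected embedded $C^k$ submanifolds, such that the closure in the set of each stratum is a union of strata. Our results are the following.

\begin{thm}\label{main}
Assume (H). There is $r_0>0$ with the following property. Let $k\ge1$ and let $Z_1,\dots,Z_m$ be subanalytic subsets of $\R^{n+1}$. Each of the sets
\begin{itemize}
\item[(i)] $B\setminus\Ab$;
\item[(ii)] the whole sphere $S(0,r)$, for any $r\le r_0$;
\item[(iii)] the whole ball $B$, if $n=3$ or in the Engel case,
\end{itemize}
has a $C^k$ stratification such that on each stratum $d$ is $C^k$ and the number of minimizers is constant. The traces of $\Ab$, of the cut locus and of the sets $\{q:(q,d(q))\in Z_j\}$ are unions of strata. The set $\Ab$ and the function $d|_\Ab$ are subanalytic.
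\end{thm}

In particular a small sphere meets any subanalytic set in finitely many components. To describe the transcendence, put
$$\Omega_R=\{z\in\C:\ |z|\ge R,\ \Rea z>0,\ \Rea(z\log z)\ge0\}.$$

\begin{thm}\label{main2}
There is a Hardy field $\mathbf H$ of germs at $+\infty$ in which each $f\ne0$ extends holomorphically to some $\Omega_R$ and satisfies $|f(\lambda)|\ge e^{-C\lambda}$ for some $C$. There is also a locally bounded function $\Lambda$ on $B\setminus\Ab$ such that the strata of Theorem \ref{main} outside $\Ab$ can be chosen as follows.

For every stratum $X$ and every $m$, the set $X\cap\{\Lambda\le m\}$ is subanalytic. If $\dim X=1$ and $m$ is large, $X\cap\{\Lambda>m\}$ is a finite union of arcs $\lambda\mapsto q(\lambda)$ with $\Lambda(q(\lambda))=\lambda$, along which the coordinates and $d$ belong to $\mathbf H$.
\end{thm}

Thus a branch, for instance of the trace of a sphere on the Martinet surface, is determined by its asymptotics modulo all the functions $e^{-C\lambda}$. This is the quasianalyticity of Il'yashenko's almost regular germs. Up to a bounded factor, $\Lambda$ is $1/d$ plus the frequency of the pendulum which governs the geodesics.

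The article is organized as follows. In Section 2 we show that a minimizer consists of a bounded number of passages near the saddle of this pendulum and of short arcs. We also show that all the minimizers to one point have comparable frequencies. In Section 3 we introduce the class with parameters generated by the passage maps and state that it is o-minimal. This is proved in Section 4. Section 5 contains the proofs of Theorems \ref{main} and \ref{main2}.

The pendulum and the analogy with Dulac's problem come from \cite{BT}, and the use of the Phragm\'en--Lindel\"of principle from \cite{Il}. Related Hardy fields are constructed in \cite{GKS}, and asymptotic expansions on nested complex domains underlie the recent preprint \cite{OAI} on limit cycles. We use no result of these two works. Our Gevrey series need not be summable, so the o-minimal structure of \cite{DS} does not apply. The valuation-theoretic arguments are modelled on \cite{DD,DMM,CL}.

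\section{Minimizers near the abnormal directions}

In this section curves are parametrized by arc length and have length at most $r_0$, which we decrease when needed. The constants implied by $O$, $\lesssim$ and $\asymp$ do not depend on the curve. We refer to \cite{ABB} for standard facts.

\subsection{The pendulum}

Let $F_3=[F_1,F_2]$, $F_4=[F_1,F_3]$, $F_5=[F_2,F_3]$, where $[X,Y]=XY-YX$. Put $P_i=\langle p,F_i\rangle$ and $(P_4,P_5)=\mu^2(-\sin\psi,\cos\psi)$. Where $\mu\neq0$ we define the vector fields
$$V=\cos\psi\,\vec P_1+\sin\psi\,\vec P_2,\qquad W=-\sin\psi\,\vec P_1+\cos\psi\,\vec P_2 ,$$
so that $VP_3=0$ and $WP_3=\mu^2$.

An abnormal covector satisfies $P_1=P_2=P_3=0$. By (H) it has $\mu\ne0$, and the control is $\pm(\cos\psi,\sin\psi)$. A minimizer does not turn back, so abnormal minimizers are projections of trajectories of $V$ in the manifold $\mathcal S=\{P_1=P_2=P_3=0,\ \mu\neq0\}$. We call these projections \emph{abnormal geodesics}.

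Those starting at $0$ are parametrized by the compact set $\mathcal S\cap T_0^*\R^n\cap\{\mu=1\}$. It has dimension at most one, and it is finite if $n=3$ or in the Engel case. We shall see in Lemma \ref{shadow} that they all minimize up to length $r_0$, so that $\Ab$ is their union with $\{0\}$.

Along a normal geodesic $(P_1,P_2)=(\cos\theta,\sin\theta)$ and
\begin{equation}\label{pend}
\dot\theta=P_3,\qquad \dot P_3=\mu^2\sin(\theta-\psi),\qquad \dot P_4,\dot P_5=O(|p|).
\end{equation}
This is a pendulum with a saddle at $\theta=\psi$ and a center at $\theta=\psi+\pi$. With $e=\frac12P_3^2+\mu^2\cos(\theta-\psi)$, we define its \emph{frequency}
$$N=(1+e^2+\mu^4)^{1/4}\asymp1+|P_3|+\mu .$$
By (H), $|p|\lesssim N^2$. Hence $\dot e=O(N^2)$ and $\dot N=O(N)$. So $N$ varies by a bounded factor along a geodesic, and from now on $N$ denotes its initial value.

\subsection{Adapted coordinates}

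Let $(X,Y)$ be a direct orthonormal frame of $D$, and $\vartheta$ the angle from $F_1$ to $X$. Take a hypersurface tangent to $X$ and transverse to $Y$, with coordinates $(x,\xi)\in\R\times\R^{n-2}$ in which $X=\partial_x$. Let $y$ be the time along $Y$ from this hypersurface. Then
$$Y=\partial_y,\qquad X=a(\partial_x+f\cdot\partial_\xi)+g\,\partial_y,\qquad (a,f,g)|_{y=0}=(1,0,0).$$
The frames used below run over bounded families, so all estimates are uniform. A curve making the angle $\alpha$ with $X$ satisfies
\begin{equation}\label{curve}
\dot x=a\cos\alpha,\qquad \dot\xi=f\dot x,\qquad \dot y=\sin\alpha+g\cos\alpha .
\end{equation}
Bracketing $\partial_x+f\cdot\partial_\xi$ once and twice with $Y$ gives, up to errors $O(|P_1|+|P_2|+|P_3|)$,
\begin{equation}\label{brackets}
p_\xi\cdot f_y=0,\qquad a\,p_\xi\cdot f_{yy}=-\mu^2\cos(\vartheta-\psi).
\end{equation}

Let $\gamma$ be an arc of a normal geodesic on which $|\alpha|$ is small. It is a graph over $x$, with arc length $t(x)$. Put $\eta=y-y_\gamma(x)$, $\chi=\xi-\xi_\gamma(x)$ and
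$$\varphi=t(x)+p_\xi(x)\cdot\chi+p_y(x)\,\eta .$$

\begin{lem}\label{calib}
Let $\tilde\gamma$ be a horizontal curve over the same $x$-interval, with small angle $\tilde\alpha$. Its length minus the increment of $\varphi$ along it equals
$$\int_{\tilde\gamma}\Big[1-\cos(\tilde\alpha-\alpha)+\cos\tilde\alpha\,\Big(\tfrac12\mu^2\cos(\vartheta-\psi)\,\eta^2+\mathcal E\Big)\Big]ds .$$
Here $\alpha,\mu,\vartheta,\psi$ are taken at the point of $\gamma$ with the same $x$, and
$$\mathcal E=O\big(N\eta^2+N^2|\eta|^3+N^2|\chi|(|\eta|+|\chi|)\big).$$
\end{lem}

\begin{proof}
We have $d\varphi=p$ along $\gamma$. By Hamilton's equations, the differential of $(X\varphi)^2+(Y\varphi)^2$ vanishes along $\gamma$. Since $Y\varphi=p_y(x)=\sin\alpha$, the first derivatives of $X\varphi$ in $(\eta,\chi)$ vanish on $\gamma$.

Now $X\varphi=aA+gp_y$, where $A$ is the sum of $p_\xi\cdot f$ and of a function affine in $(\eta,\chi)$. So $A$ and its first derivatives in $(\eta,\chi)$ are $O(1)$ on $\gamma$, and its higher derivatives are those of $p_\xi\cdot f$. Taylor's formula and (\ref{brackets}) give $X\varphi=\cos\alpha-\frac12\mu^2\cos(\vartheta-\psi)\eta^2-\mathcal E$. It remains to integrate $1-\cos\tilde\alpha\,X\varphi-\sin\tilde\alpha\,Y\varphi$.
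\end{proof}

\subsection{A minimizer has few oscillations}

Put $\Delta=|P_3|/N+|\dot P_3|/N^2$. If $\Delta$ is small and $N$ is large, then $\mu\asymp N$ and the pendulum is close to its saddle or to its center. The next proof uses shortcuts in the spirit of \cite{HL}.

\begin{lem}\label{few}
For each $\delta>0$ there is $K$ such that, on any normal minimizer, the set $\{\Delta\ge\delta\}$ is covered by $K$ intervals of length $1/N$.
\end{lem}

\begin{proof}
We may assume that $N$ is large. Suppose $\Delta(t_0)\ge\delta$ and use the time $N(t-t_0)$. As $N\to\infty$, the limits of $\theta$ are nonconstant solutions of pendulum equations with constant coefficients, and they form a compact set.

In the Heisenberg group a minimizing control has $\theta'$ constant and makes at most one turn. By compactness and the continuity of the Heisenberg distance, there are $T,c>0$ such that the control on $[t_0,t_0+T/N]$ can be replaced by one which is shorter by $c/N$ and has the same iterated integrals of order at most two. This moves the end-point by $O(N^{-3})$.

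Do this on $j$ disjoint intervals. We gain $cj/N$ and move the end-point by $O(jN^{-3})$. By (H) and the ball-box theorem, it can be brought back at a cost $O(j^{1/3}/N)$. Hence $j$ is bounded.
\end{proof}

\begin{lem}\label{center}
There are $\delta_0,T,N_0$ such that a minimizer which is not abnormal and has $N\ge N_0$ contains no interval of length $T/N$ on which $\Delta\le\delta_0$ and $\cos(\theta-\psi)<0$.
\end{lem}

\begin{proof}
On such an interval $\theta$ is almost constant. Apply Lemma \ref{calib} with $\vartheta$ constant, equal to the initial value of $\theta$. Take $\eta=s\eta_0$, where $\eta_0\neq0$ is a combination of the first $n-1$ Dirichlet sine functions of the $x$-interval. Let $\chi$ be given by (\ref{curve}), with initial value $0$. We choose $\eta_0$ so that the final value of $\chi$ is $O(s^2)$; this imposes $n-2$ linear conditions.

We have $|\chi|\lesssim\int|\eta|$ and $|\tilde\alpha-\alpha|\lesssim|\eta'|+|\eta|+|\chi|$. So the integral of Lemma \ref{calib} is at most $\int(C\eta'^2-cN^2\eta^2)+O(s^3)$. For $T$ large this is at most $-c's^2$.

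Continue with the original control. The final point moves by some $v=O(s^2)$, and the length changes by at most $\langle p,v\rangle-c's^2+o(s^2)$, where $p$ is the final covector. The end-point mapping is a submersion at our minimizer and $p$ is its Lagrange multiplier. So $v$ can be cancelled with a change of length $-\langle p,v\rangle+o(s^2)$. This gives a shorter curve.
\end{proof}

Together the two lemmas give the following.

\begin{prop}\label{pieces}
For each small $\delta>0$ there is $K$ such that every minimizer which is not abnormal is made of at most $K$ arcs. Each arc either has length at most $K/N$, or satisfies $|\theta-\psi|+|P_3|/N\le\delta$ and $\mu\asymp N$, with constants independent of $\delta$.
\end{prop}

Let $\ell$ be the length of the minimizer. If $N\ell$ is large there is an arc of the second kind. Then $\mu\asymp N$ and $\dot\psi=O(1)$ along the whole curve, by (\ref{pend}).

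On an arc of the second kind, the functions $v_\pm=\theta-\psi\pm P_3/\mu$ satisfy $\dot v_\pm=\pm\mu v_\pm+O(1+\mu|\theta-\psi|^3)$. Integrating the equations for $|v_\pm|$ and absorbing the cubic term, we get $\int\mu|v_\pm|\,dt\lesssim1$. Therefore
\begin{equation}\label{integral}
\int_0^\ell|P_3|\,dt\lesssim1,\qquad\text{and}\qquad\int_0^\ell|\theta-\psi|\,dt\lesssim1/N\quad\text{if $N\ell$ is large.}
\end{equation}
The first bound is trivial when $N\ell$ is bounded, so it holds in all cases.

\subsection{Comparison of two minimizers}

In adapted coordinates put $E=\int(1-\cos\alpha)\,dt$. The following lemma is a stable form of the optimality proof of Liu and Sussmann \cite{LS}.

\begin{lem}\label{shadow}
Let $\gamma$ have length $\ell$. Suppose that it is either a minimizer which is not abnormal, with $N\ell$ large and $\eps=1/N$, or an abnormal geodesic, with $\eps=0$. There are adapted coordinates in which $|\vartheta-\psi|\lesssim\eps$ and $E\lesssim\eps$ along $\gamma$. Moreover every curve $\tilde\gamma$ with the same end-points and of length $\tilde\ell\le\ell$ satisfies
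$$\int\tilde y^2\,dt\lesssim\eps^3,\qquad \tilde E-E=\tilde\ell-\ell+O(\eps^{3/2}).$$
In particular an abnormal geodesic is the only minimizer between its end-points.
\end{lem}

\begin{proof}
Suppose $\eps>0$. The covector $\mathsf p=\eps^2p$ has velocity $\cos(\theta-\psi)V+\sin(\theta-\psi)W$. Write $\mathsf p=\exp(sW)\hat{\mathsf p}$ with $P_3(\hat{\mathsf p})=0$. Then $s=O(\eps^2|P_3(p)|)$, and $\hat{\mathsf p}$ is within $O(\eps^2)$ of $\mathcal S$. Since $V$ is tangent to $\{P_3=0\}$, the velocity of $\hat{\mathsf p}$ is $\cos(\theta-\psi)V(\hat{\mathsf p})+O(|s|)$. By (\ref{integral}) and Gronwall's lemma, $\hat{\mathsf p}$ stays within $O(\eps^2)$ of a trajectory of $V$ in $\mathcal S$.

Let $\bar\gamma$ be the corresponding abnormal geodesic; if $\eps=0$, let $\bar\gamma=\gamma$. Choose adapted coordinates in which $\bar\gamma$ is the $x$-axis. Along $\gamma$ we get $\xi=O(\eps^2)$, $y=O(\eps^2(1+|P_3|))$ and $\vartheta-\psi=O(\eps)$. Hence
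$$E\lesssim\eps,\qquad |y|\lesssim\eps,\qquad\int|y|\lesssim\eps^2,\qquad\int y^2\lesssim\eps^3 .$$

The abnormal covector of $\bar\gamma$ has a constant component $\bar p_\xi$. By (\ref{brackets}), $\xi_0=-\bar p_\xi\cdot\xi$ satisfies on any horizontal curve
$$\dot\xi_0=\dot x\,\big(c(x)y^2+O(|y|^3+|y||\xi|)\big),\qquad c(x)\asymp1 .$$
Put $J=\eps^3+\int\tilde y^2$. By (\ref{curve}), $\sup|\tilde y|^3\lesssim J$ and $|\tilde\xi|\lesssim\eps^2+\sqrt{\ell J}$. The increments of $x$ and of $\xi_0$ are the same on both curves. Since $r_0$ is small, this gives respectively
$$\tilde E-E=\tilde\ell-\ell+O(\eps^2+\sqrt{\ell J}),\qquad J\lesssim\eps^3+\tilde E\sup\tilde y^2 .$$
So $J\lesssim\eps^3+\eps J^{2/3}+\sqrt\ell\,J^{7/6}$. The last term can be absorbed, and $J\lesssim\eps^3$. If $\eps=0$ we get $\tilde y=0$, so $\tilde\gamma$ runs along $\gamma$.
\end{proof}

Thus $\Ab$ is compact and subanalytic, and so is the graph of $d|_\Ab$. A minimizer ending outside $\Ab$ is not abnormal and has a unique normal covector. We define its \emph{scale}
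$$\nu=N+1/\ell .$$

\begin{prop}\label{compare}
If $r_0$ is small, there is $C_0$ such that two minimizers ending at the same point of $B\setminus\Ab$ have scales in a ratio at most $C_0$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of pairs $\gamma,\tilde\gamma$ with $\ell\to0$ and $\tilde N+1/\ell=o(N)$. We apply Lemma \ref{shadow} to $\gamma$, with $\eps=1/N$.

We have $\tilde E\lesssim\eps$, while $|\dot{\tilde\alpha}|\lesssim\tilde N=o(1/\eps)$ and $\ell/\eps\to\infty$. Hence $\sup|\tilde\alpha|\to0$, and so $\sup|\dot{\tilde y}|\to0$. Since $\int\tilde y^2\lesssim\eps^3$, it follows that $\sup|\tilde y|=o(\eps)$. Integrating by parts and using (\ref{integral}) for $\tilde\gamma$,
$$\tilde E\lesssim\int\tilde\alpha\sin\tilde\alpha=\int\tilde\alpha\,\dot{\tilde y}+O(\eps^{3/2})\lesssim\sup|\tilde y|\Big(1+\int|\dot{\tilde\alpha}|\Big)+\eps^{3/2}=o(\eps).$$
Therefore $E=o(\eps)$. As $|\dot\alpha|\lesssim1/\eps$, we also get $\sup|\alpha|\to0$.

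Both curves are now graphs over the same $x$-interval, and Lemma \ref{calib} applies. They have the same length and the same end-points, so the integral in that lemma is zero. Since $|\chi|\lesssim\int|\eta|$, it is also at least $cN^2\int\eta^2$. Hence $\tilde\gamma=\gamma$. This curve has two different normal covectors, so it is abnormal, a contradiction.
\end{proof}

\paragraph{Geometric interpretation}
A single large parameter controls all the minimizers to a given point. They can still pass near the saddle for different times, so several exponentially small terms compete.

\section{Passage maps and tame families}

\subsection{Gevrey series}

Let $\GG_n$ be the algebra of formal series $F=\sum F_j(x)\eps^j$ whose coefficients are real holomorphic functions on a common neighborhood of $0\in\C^n$, with $|F_j|\le C^{j+1}j!$. By Cauchy's inequalities, this bound is equivalent to the following property: for some $c,C$ and every $m\geq1$, the series $F$ agrees modulo $\eps^{m}$ with a holomorphic function $F^m(x,\eps)$ bounded by $C$ for $|\eps|\le c/m$.

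The \emph{value} of $F$ at $(x,\eps)$ is $F^m(x,\eps)$ with $m=\lfloor c'/|\eps|\rfloor$ and $c'$ small. By Schwarz's lemma it is independent of all choices up to $O(e^{-c''/|\eps|})$.

We can apply the usual theorems on holomorphic functions to the $F^m$. Therefore Gevrey series are stable under products, substitutions in $x$, substitutions $\eps\mapsto\eps g(x)$ and Weierstrass division. These operations commute with taking values, up to errors of the same form.

\subsection{The passage near a saddle}

Let $R=(R_1,R_2,R_3)$ be real and holomorphic near $0$ in the variables $(u,v,w)\in\C\times\C\times\C^m$. Consider the system
\begin{equation}\label{slow}
u'=u+\eps R_1,\qquad v'=-v+\eps R_2,\qquad w'=\eps R_3 .
\end{equation}
Following Shilnikov \cite{Sh}, we prescribe $x=(v(0),u(\zeta),w(0))$ and integrate along the segment $[0,\zeta]$:
\begin{gather*}
u(s)=e^{s-\zeta}u(\zeta)-\eps\int_s^\zeta e^{s-\sigma}R_1\,d\sigma,\qquad
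v(s)=e^{-s}v(0)+\eps\int_0^se^{\sigma-s}R_2\,d\sigma,\\
w(s)=w(0)+\eps\int_0^sR_3\,d\sigma .
\end{gather*}
For a small $\delta>0$, this is a uniform contraction on a fixed ball of continuous functions whenever
\begin{equation}\label{dom}
|x|<\delta,\qquad|\eps\zeta|<\delta,\qquad\Rea\zeta>-1 .
\end{equation}
The \emph{passage map} $S(x,\eps,\zeta)=(u(0),v(\zeta),w(\zeta))$ is thus holomorphic and bounded on (\ref{dom}). We always take $\delta$ small enough for the next lemma.

\begin{lem}\label{gevrey}
There is a Gevrey series $\Phi(x,\tau,E,\eps)$, with coefficients defined for $|x|,|\tau|<\delta$ and $|E|<3$, such that on (\ref{dom}), as $\eps\to0$,
$$S(x,\eps,\zeta)=\Phi(x,\eps\zeta,e^{-\zeta},\eps)+O(e^{-c/|\eps|}).$$
\end{lem}

\begin{proof}
We use Neishtadt's averaging \cite{Ne}. Let $X_0=u\partial_u-v\partial_v$. The flow of $iX_0$ is a circle action which preserves polydiscs. So a holomorphic field $Y$ is the sum of its average $\langle Y\rangle$, which commutes with $X_0$, and of a bracket $[X_0,Y']$. Both $\langle Y\rangle$ and $Y'$ are $O(\|Y\|)$.

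Start from $Z_0=0$ and $Y_0=\eps R$. The time-one flow of $Y_j'$ changes $X_0+Z_j+Y_j$ into $X_0+Z_{j+1}+Y_{j+1}$, with $Z_{j+1}=Z_j+\langle Y_j\rangle$. If the polydisc is shrunk by $c_1/m$ at each step, then $\|Y_{j+1}\|\le Cm|\eps|\,\|Y_j\|\le\frac12\|Y_j\|$ for $|\eps|\le c/m$.

After $m$ steps we obtain, on a fixed polydisc, a change of variables $\Psi_m=\mathrm{id}+O(\eps)$ and a field $X_0+Z_m+O(|\eps|2^{-m})$. Here
$$Z_m=\eps\,(uA_m\partial_u+vB_m\partial_v+G_m\partial_w),$$
and $A_m,B_m,G_m$ are bounded functions of $(uv,w,\eps)$. The steps do not depend on $m$, and $Y_j$ is divisible by $\eps^{j+1}$. So all these objects stabilize modulo $\eps^m$.

For the field $X_0+Z_m$, put $u=e^{s-\zeta}\tilde u$, $v=e^{-s}\tilde v$, $t=s/\zeta$, $\tau=\eps\zeta$ and $E=e^{-\zeta}$. The equations become
$$\frac{d}{dt}(\tilde u,\tilde v,w)=\tau\,(\tilde uA_m,\tilde vB_m,G_m)(E\tilde u\tilde v,w,\eps),\qquad0\le t\le1 .$$
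The boundary conditions bear on $\Psi_m(E\tilde u,\tilde v,w)$ at $t=0$ and on $\Psi_m(\tilde u,E\tilde v,w)$ at $t=1$. The implicit function theorem solves them on a domain independent of $m$. We obtain bounded holomorphic outputs $\Phi^m(x,\tau,E,\eps)$ for $|\eps|\le c/m$, which stabilize modulo $\eps^m$ and define $\Phi$.

The image of this solution by $\Psi_m$ satisfies the integral equations up to $O(2^{-m})$. Hence $S-\Phi^m=O(2^{-m})$, and we take $m=\lfloor c'/|\eps|\rfloor$.
\end{proof}

\subsection{The class with parameters}

\begin{defi}
For $\lambda\ge1$, let $\RR_\lambda$ be the ordered field $\R$ with a constant for each real number, a constant symbol for $\lambda$, the restricted analytic functions, and the functions
\begin{equation}\label{prim}
(x,\kappa,t)\longmapsto S(x,\kappa/\lambda,\lambda t).
\end{equation}
Here $S$ is any passage map, and the function is restricted to any compact box in $\{|x|<\delta,\ \kappa>0,\ t\ge0,\ \kappa t<\delta\}$. The language does not depend on $\lambda$.

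A set $X\subset\R^n\times[1,\infty)$ is a \emph{tame family} if each $X\cap\{\lambda\le m\}$ is globally subanalytic, and if one first-order formula defines the fibre $X_\lambda$ in $\RR_\lambda$ for all large $\lambda$.
\end{defi}

For bounded $\lambda$, every formula defines a globally subanalytic set of pairs $(x,\lambda)$. Replacing $\lambda$ by $\varrho\lambda$ in (\ref{prim}) amounts to replacing $(\kappa,t)$ by $(\kappa/\varrho,\varrho t)$. So if $X$ is a tame family, then for each $M$ the \emph{slabs}
$$\{(x,\varrho):x\in X_{\varrho\lambda},\ 1/M\le\varrho\le M\}$$
form a tame family too. In particular the closure of a tame family is a tame family.

\begin{thm}\label{tame}
\begin{enumerate}
\item Every sentence is true in $\RR_\lambda$ for all large $\lambda$, or false for all large $\lambda$. The resulting complete theory $\mathsf T$ is o-minimal.
\item The germs of the functions $f(\lambda)$ whose graph is a tame family form a Hardy field $\mathbf H$. Each $f\neq0$ in $\mathbf H$ extends holomorphically to some $\Omega_R$ and satisfies $e^{-C\lambda}\le|f(\lambda)|\le e^{C\lambda}$ for some $C$ and all large $\lambda$.
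\end{enumerate}
\end{thm}

\begin{cor}\label{comp}
A tame family $X$ has finitely many connected components, and they are tame families. For large $\lambda$, it is a finite union of tame families $X^j$ such that $X^j\cap\{\lambda\ge m\}$ is connected for all large $m$.
\end{cor}

\begin{proof}
Take a cell decomposition of $X$ in the theory $\mathsf T$ \cite{vdD}. For large $\lambda$ its formulas define connected cells $X^j_\lambda$. Each of them contains a definable point, which is continuous in $\lambda$ by part 2 of the theorem. So $X^j\cap\{\lambda\geq m\}$ is connected. The part of $X$ where $\lambda\le m$ has finitely many components, all subanalytic.
\end{proof}

\section{Proof of the o-minimality theorem}

We compare $\RR_{z_1}$ and $\RR_{z_2}$ for two infinitely large numbers $z_1,z_2$. To do so we move the points of the first structure to the second along holomorphic functions of $z$.

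On the boundary of $\Omega_R$, the error of Lemma \ref{gevrey} is smaller than every power of $e^{-z}$. So all computations there are computations with Gevrey series. The Phragm\'en--Lindel\"of principle carries their results back to the real axis.

\subsection{Weierstrass systems}

In a valued field we write $a\pe b$, $a\prec b$, $a\asymp b$ when $a/b$ lies in the valuation ring, lies in its maximal ideal $\mm$, or is a unit. Elements $\pe1$ are called \emph{limited}, and the others \emph{infinite}.

A \emph{Weierstrass system} is a sequence of algebras $\WW_n\supset\R\{x_1,\dots,x_n\}$ with retractions $f\mapsto\bar f$ onto $\R\{x\}$, subject to three conditions. The operations in (W1) and (W2) must be defined in $\WW$, satisfy their usual identities and commute with the retractions.
\begin{itemize}
\item[(W1)] Substitution of elements $g$ with $\bar g(0)=0$; extraction of the Taylor coefficients $f_\alpha(y)$ of $f(x,y)$ in $x$; and the splitting
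$$f(x_1,x_2,y)=f_1(x_1,x_1x_2,y)+x_2f_2(x_2,x_1x_2,y).$$
\item[(W2)] Inversion of $g$ if $\bar g(0)\ne0$; Weierstrass division by $g$, and preparation of $g$, if $\bar g(0,x_n)\not\equiv0$.
\item[(W3)] Every $f\neq0$ can be written $cg$ with $c\in\WW_0$ and $\bar g\ne0$.
\end{itemize}
The Gevrey series form such a system, with $\bar F=F_0$.

The system \emph{acts} on a valued field $L\supset\R$ if each $f$ has values $f(y)\in\bar f(0)+\mm$ at the points $y\in\mm^n$, compatibly with sums, products and substitutions. A subfield $K\supset\R$ of $L$ is \emph{closed} if it is real closed, has residue field $\R$ and is stable under the action.

\begin{lem}\label{prep}
Let $K$ be closed, $f\in\WW_{n+m}$ and $y\in\mm_K^m$. Then either $f(x,y)=0$ identically in $x$, or $f(x,y)=f_\alpha(y)\,g(x,y')$ for some $\alpha$, some tuple $y'$ in $\mm_K$ and some $g$ with $\bar g(x,0)\not\equiv0$. If $n=1$, it follows that $f(x,y)=p(x)(1+g_1(x,y'))$ with $p\in K[x]$ and $\bar g_1(0)=0$.
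\end{lem}

\begin{proof}
We first show that every vector $f\in(\WW_{n+m})^r$ is a finite sum
\begin{equation}\label{noeth}
f(x,y)=\sum G_\alpha(x,y)f_\alpha(y),\qquad G_\alpha\in\WW_{n+m}.
\end{equation}
We use induction on $m$. For fixed $m$ it is enough to treat $r=1$. Indeed, subtracting the sum obtained for the first component leaves a vector with first component zero, whose coefficients lie in the module generated by the $f_\alpha$.

For $r=1$ we may assume by (W3) that some $\bar f_\beta\ne0$. If $m=0$, then $f_\beta$ is a unit and we are done. Otherwise a linear change of $y$ lets us divide: $f=hf_\beta+\sum_{i<d}\rho_iy_m^i$, with $\rho_i$ independent of $y_m$. Apply the induction hypothesis to the vector $(\rho_i)$. The coefficient of $x^\alpha$ in the remainder is $f_\alpha-h_\alpha f_\beta$, and (\ref{noeth}) follows.

Now evaluate (\ref{noeth}) at the given $y$, and let $c$ be the largest of the $f_\alpha(y)$ which occur. If $c\ne0$, write $f_\alpha(y)/c=s_\alpha+t_\alpha$ with $s_\alpha\in\R$ and $t_\alpha\in\mm_K$. Take $g=\sum(s_\alpha+t_\alpha)G_\alpha$ and $y'=(y,t)$. One Taylor coefficient of $g(x,y')$ in $x$ equals $1$, so $\bar g(x,0)\not\equiv0$. The last assertion is Weierstrass preparation.
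\end{proof}

\begin{lem}\label{ext}
Let $K\subset L$ be closed and $u\in L$. Assume one of the following.
\begin{itemize}
\item[(a)] For each $k\in K$ there is $k'\in K$ with $u-k'\prec u-k$.
\item[(b)] Rational powers $u^q\in L$ are given, and $u^q\not\asymp c$ for all $q\ne0$ and $c\in K$.
\end{itemize}
Then $K$ and $u$ (or its powers) generate a closed field $K\langle u\rangle$. Its nonzero elements have respectively the form
$$c\,\Big(1+g\Big(\frac{u-k}m,y\Big)\Big),\qquad c\,u^q\Big(1+g\Big(\frac{u^{1/d}}{c_1},\frac{c_2}{u^{1/d}},y\Big)\Big),$$
where $c,k,m,c_1,c_2,y$ are in $K$, the arguments of $g$ are in $\mm$, and $\bar g(0)=0$. Up to isomorphism, $K\langle u\rangle$ with its action depends only on $K$ and on the relations $\prec$ between the $u-k$, respectively the $u^q$, and the elements of $K$.
\end{lem}

\begin{proof}
Consider the same expressions with an arbitrary $f\in\WW$ in place of $1+g$. They form a ring, because two of them can be rewritten on a common smaller ball $u-k\prec m$, or on a common smaller annulus $c_2\prec u^{1/d}\prec c_1$. We show that each is zero or has the stated form.

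In case (a), Lemma \ref{prep} reduces the question to a polynomial in $u$, hence to factors $u-k_1$ and $(u-k_1)^2+k_2^2$. Choose $k,m$ with $u-k\prec m\prec k-k_1$ and expand these factors at $k$. This gives the stated form.

In case (b), split $f$ as in (W1), noting that $x_1x_2=c_2/c_1\in K$, and apply Lemma \ref{prep} to both parts. We get a finite sum of terms $c_ju^{j/d}(1+g_j)$ with distinct $j$. One term dominates all the others, and we factor it out.

The ring is therefore a field, stable under the action, with residue field $\R$ and divisible value group. It is henselian by (W2), hence real closed. The reductions used only computations in $K$ and the stated relations, which proves the last assertion.
\end{proof}

\subsection{Fields of boundary values}

The map $\phi=z\log z$ sends $\Omega_R$ onto the complement of a bounded set in the right half-plane. Let $h$ be holomorphic near $\Omega_R$, with $R$ large and $|h|\le e^{C|z|}=e^{o(|\phi|)}$. We use two classical facts \cite{Ko}.
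\begin{itemize}
\item[(P1)] If $|h|\le1$ on the two unbounded boundary curves, then $\log|h(z)|\le9CR^2\log R/|z|$.
\item[(P2)] If $|h|\le e^{-c|z|}$ on these curves, then $h=0$.
\end{itemize}
For (P1), apply the Phragm\'en--Lindel\"of principle to $h\exp(-9CR\rho/(\phi+\rho))$ with $\rho=R\log R$. For (P2), the logarithmic integral of the bounded function $h$ diverges, because $\int dr/(r\log r)=\infty$.

We now work in a saturated nonstandard universe of cardinality $\kappa_0>2^{\aleph_0}$. Assuming that one exists is harmless for a statement such as Theorem \ref{tame}, see \cite{HK}. The words \emph{limited} and \emph{infinitesimal} have their usual meaning in ${}^*\C$. All functions are internal, and all constants $c,C$ are standard. A bound which holds with some constant at each point of an internal set holds uniformly on it.

Fix an infinite $\omega>0$. Let $\Omega=\bigcup_{c>0}{}^*\Omega_{\omega^c}$, and let $\Gamma$ be its upper boundary curve. On $\Gamma$ we have $\pi/2-\Arg z\asymp1/\log|z|$.

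At $z\in\Gamma$, call a number \emph{moderate} if its modulus is at most $e^{c|z|}$ for every $c>0$. Call it \emph{negligible} if its modulus is at most $e^{-c|z|}$ for some $c>0$. The moderate numbers modulo the negligible ones form a valued field $\mathbb L_z$, on which $\GG$ acts with $\eps=1/z$. Let $\mathbb L$ be the ring of everywhere moderate functions on $\Gamma$ modulo the everywhere negligible ones. We write $\lambda\in\mathbb L$ for the function $z$.

\begin{defi}
A \emph{boundary field} is a subfield $K\subset\mathbb L$ containing $\R$ and $\lambda$, stable under $\GG$, whose image in each $\mathbb L_z$ is closed.

We denote by $\HH(K)$ the ring of functions which are holomorphic near $\Omega$, real on the real axis and $O(e^{C|z|})$ on each ${}^*\Omega_{\omega^c}$, and whose class on $\Gamma$ belongs to $K$.
\end{defi}

A boundary field is real closed, hence ordered. Its valuation is the one given by its order, so it does not depend on $z$. By (P2), $\HH(K)$ embeds in $K$. By (P1):
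\begin{equation}\label{inside}
\begin{array}{c}\text{if $h\in\HH(K)$ is limited in $K$, with residue $s$,}\\ \text{then $h-s$ is infinitesimal on all of $\Omega$.}\end{array}
\end{equation}

Let $L_0=z$, $L_{k+1}=\log L_k$ and $w_k=\Arg L_k$. On $\Gamma$ we have $w_{k+1}\sim w_k/|L_{k+1}|$. We write $O_*$ for any function on $\Gamma$ whose modulus is at most $w_k$ for every $k$. Such functions are stable under sums and limited multiples, and are $o(1/\log|z|)$. An element is \emph{slow} if it is $\prec L_k$ for all $k$. It is \emph{exponentially small} if it is $\pe e^{-c\lambda}$ for some $c>0$.

\begin{defi}
A boundary field $K$ is \emph{admissible} if it contains all $L_k^q$ and $e^{q\lambda}$, $q\in\Q$, and satisfies:
\begin{itemize}
\item[(A1)] $\Arg h\ge-O_*$ whenever $h>0$ and $1\pe h\pe\lambda$;
\item[(A2)] each $k\neq0$ in $K$ has a \emph{lift}, that is an invertible $h\in\HH(K)$ such that $h/k-1$ is exponentially small.
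\end{itemize}
It is \emph{logarithmic} if moreover every positive element is $e^\beta$ for some $\beta\in K$ with $\beta\pe\lambda$. It is \emph{full} if in addition $e^\beta\in K$ for all such $\beta$.
\end{defi}

Let $K$ be admissible. Dividing by a lift and using (\ref{inside}), we see that $\HH(K)$ is a field. Comparing a positive element with the square of a lift of its square root, we see that evaluation at a real $z\in\Omega$ is an embedding of ordered fields into ${}^*\R$. We denote its image by $\HH(K)(z)$.

Applying (A1) to quotients gives, for positive $h$ and $g$,
\begin{equation}\label{mono}
1\pe h\pe g\pe\lambda\quad\Longrightarrow\quad-O_*\le\Arg h\le\Arg g+O_* .
\end{equation}
In particular limited elements have imaginary part $O_*$.

Call a function $\gamma$ on $\Gamma$ \emph{regular}, of sign $\sigma=\pm1$, if $\sigma\Rea\gamma$ is everywhere positive infinite and $\sigma\Ima\gamma\ge-O_*$.

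\begin{lem}\label{reg}
Let $K$ be admissible and let $\beta\in K$ be positive infinite, with $\beta\pe\lambda$. Then $\beta$ is regular of sign $+$, and $|\beta|^{1/2}\le\Rea\beta\pe\Rea z$. If $\beta$ is slow, then $\Ima\beta=O_*$.
\end{lem}

\begin{proof}
By (\ref{mono}), $-O_*\le\Arg\beta\le\pi/2-c/\log|z|$. If $\beta\pe\sqrt\lambda$, then even $\Arg\beta\le\pi/4+o(1)$. This gives the lower bound for $\Rea\beta$. The upper bound follows by considering $C\lambda-\beta$.

If $\beta\se L_k$ for some $k$, then $\Arg\beta\ge w_k/2>0$. If $\beta$ is slow, then $|\Ima\beta|\le2|\beta|w_{k+1}\le w_k$ for every $k$.
\end{proof}

It follows that logarithms in $K$ are unique. In a logarithmic field they form a $\Q$-vector space which contains all the limited elements.

\subsection{Construction of a large field}

\begin{lem}\label{adjoin}
Let $K$ be logarithmic. Let $\beta_1,\beta_2,\dots$ be finitely or countably many functions, holomorphic near $\Omega$ and real on the real axis, with $\beta_i\pe z$ on $\Omega$ and $\Rea\beta_i\pe\Rea z$ on $\Gamma$. Assume that
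$$\gamma=\log c+\sum q_i\beta_i$$
is regular for every $c>0$ in $K$ and every nonzero finitely supported rational vector $(q_i)$. Then $K$ and the $e^{q\beta_i}$ generate an admissible field $K'$. It is logarithmic if it contains the $\beta_i$.
\end{lem}

\begin{proof}
Call the $e^\gamma$ and the positive elements of $K$ \emph{monomials}. By regularity, each $e^\gamma$ is either everywhere infinite or everywhere infinitesimal. So Lemma \ref{ext}(b) applies to $e^{\beta_1},e^{\beta_2},\dots$ in turn, in the same way at each $z\in\Gamma$. We obtain a boundary field $K'$.

Each positive element of $K'$ is a monomial times a factor $1+g(x,y)$. Here $g\in\GG$, the $x$ are infinitesimal monomials, and the $y$ are infinitesimals from an earlier step. This gives the last assertion. We prove (A1) and (A2) by induction on the step.

\emph{Property (A1).} If $1\pe e^\gamma\pe\lambda$, then $\gamma$ and $L_1-\gamma$ have sign $+$. So $-O_*\le\Ima\gamma\le\pi/2+O_*$, and the monomials satisfy (A1) and (\ref{mono}).

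Since $g$ is real, it remains to show that $\Ima x=O_*$ for an infinitesimal monomial $x=1/m$. This is clear if $m\se\lambda^c$ for some $c>0$. If $m$ is slow, then $\Arg m=O_*$. Otherwise $L_{k+1}^2\pe m\pe L_k^2$ for some $k\ge0$. Then $|\Arg m|\le3w_k$, so $\Ima x\pe w_k/|L_{k+1}|^2=O_*$.

\emph{Property (A2).} Monomials have lifts, and so do the $y$ by induction. Write $g=\sum g_j\eps^j$ and put
$$b(\cdot,s)=\sum_{j\ge1}g_j\frac{s^{j-1}}{(j-1)!},\qquad g^\natural(\cdot,z)=g_0+\int_0^cb(\cdot,s)e^{-zs}\,ds ,$$
with $c$ small and rational. Then $g^\natural=g_0+O(1/|z|)$ for $\Rea z>0$. Integrating by parts $\lfloor c'|z|\rfloor$ times gives $g^\natural=g-e^{-cz}g^\flat$ up to a negligible error, where $g^\flat=\sum_{j\ge1}\partial_s^{j-1}b(\cdot,c)\,\eps^j$ is a Gevrey series.

The lifts $\tilde x,\tilde y$ of $x,y$ are infinitesimal on $\Omega$ by (\ref{inside}). So $1+g^\natural(\tilde x,\tilde y,z)$ is an invertible element of $\HH(K')$, and it is a lift of $1+g(x,y)$.
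\end{proof}

The same proof provides a first logarithmic field. Start from the boundary field obtained by adjoining the roots of $\lambda$ to the fraction field of $\GG_0$, and adjoin the powers of $e^\lambda,L_1,L_2,\dots$. The exponents of the monomials are the sums $\sum_{k\ge0}q_kL_k$, which are regular when nonzero.

\begin{lem}\label{fullfield}
A logarithmic field is contained in a full field of the same cardinality.
\end{lem}

\begin{proof}
Suppose that $b\pe\lambda$ is not a logarithm. We may replace it by a lift. Each $\log c+qb$ with $q\neq0$ is infinite, hence regular by Lemma \ref{reg}. So Lemma \ref{adjoin} adjoins $e^b$. We iterate, taking unions at limit stages.
\end{proof}

Let $z_0\in\Omega$ be real. A number $a\in{}^*\R$ is \emph{subexponential} at $z_0$ if $|a|\le e^{cz_0}$ for every $c>0$. It is \emph{exponentially close} to a set if it is within $e^{-cz_0}$ of a point of the set, for some $c>0$. The next proposition is the heart of the proof.

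\begin{prop}\label{hit}
Let $K$ be full, with $|K|<\kappa_0$, and put $\HH=\HH(K)$. Let $a$ be subexponential at $z_0$ and not exponentially close to $\HH(z_0)$. Then $a\in\HH(K')(z_0)$ for some full $K'\supset K$ of the same cardinality.
\end{prop}

\begin{proof}
Say that $a$ is \emph{of limit type} if it satisfies condition (a) of Lemma \ref{ext} over $\HH(z_0)$. If it is not, some $a-h(z_0)$ has a valuation which does not occur in $\HH(z_0)$. We then say that this number is \emph{new}.

\emph{Step 1: numbers of limit type.} Fix $m_0\in\HH$ with $m_0(z_0)\succ a$ and $m_0(z_0)$ subexponential. We look for a function $u$, holomorphic near $\Omega$ and real on the real axis, with $u(z_0)=a$ and $|u|\le|m_0|$ on $\Omega$. We also require, for all $h,m\in\HH$ with $a-h(z_0)\prec m(z_0)$, that
$$(u-h)/m\quad\text{be infinitesimal on $\Gamma$, with imaginary part $O_*$.}$$

Given finitely many pairs $(h_i,m_i)$, including $(0,m_0)$, let $h$ be the $h_i$ closest to $a$ at $z_0$, and let $m$ be the smallest $m_i$. Take $u=h+tm$, where $t$ is the infinitesimal real constant for which $u(z_0)=a$. Then
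$$(u-h_i)/m_i=(h-h_i)/m_i+t\,m/m_i ,$$
so these conditions hold. By saturation some $u$ satisfies them all.

No $u-h$ with $h\in\HH$ is exponentially small. So by (A2), $u$ satisfies condition (a) of Lemma \ref{ext} over $K$ at each $z\in\Gamma$. In the normal forms of that lemma we may take $k,m\in\HH$. Then $x=(u-k)/m$ is holomorphic, infinitesimal on $\Omega$, and has imaginary part $O_*$. The proof of Lemma \ref{adjoin} now shows that $K\langle u\rangle$ is admissible. It has the same value group as $K$, so it is logarithmic. We conclude by Lemma \ref{fullfield}.

\emph{Step 2: a chain of logarithms.} Otherwise some $u_0=|a-h_0(z_0)|$ is new, and $\log u_0\prec z_0$. Since $K$ is full, $\log u_0$ is at infinite distance from every point of $\HH(z_0)$. If it is not of limit type, we write it as $h_1(z_0)\pm u_1$ with $u_1$ new. Continuing in this way, we get
$$\log u_i=h_{i+1}(z_0)+\sigma_{i+1}u_{i+1},\qquad h_{i+1}\in\HH,\quad\sigma_{i+1}=\pm1,$$
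with $u_{i+1}$ new, positive infinite, and $u_{i+1}\pe\log u_i$. If some $\log u_i$ is of limit type, we adjoin it by Step 1 and recover $a$ by taking exponentials. So assume that the chain is infinite. It is enough to adjoin $u_1$.

\emph{Step 3: interpolation.} For $i\ge1$, an \emph{$i$-interpolant} is a function $\beta$, holomorphic near $\Omega$ and real on the real axis, such that $|\beta|\le|z|$, $\beta(z_0)=\log u_i$, and the following holds: for every $b\in\HH$ with $b\pe\lambda$, the function $\beta-b$ is regular, with the sign of $\beta(z_0)-b(z_0)$.

Interpolants exist by saturation. Indeed, take finitely many $b$, including $0$ and $L_1$, and a standard integer $M$. Let $b_-$ and $b_+$ be those closest to $\log u_i$ at $z_0$, from below and from above. Put
$$\beta=(1-t)(b_-+M)+t(b_+-M),$$
where $t\in{}^*[0,1]$ is chosen so that $\beta(z_0)=\log u_i$. For $b\le b_-$, the function $\beta-b$ is a convex combination of two elements $\ge M$ of $K$. By Lemma \ref{reg} it has real part at least $M-1$ and imaginary part at least $-O_*$. The case $b\ge b_+$ is symmetric.

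If $\beta$ is an $(i+1)$-interpolant, the field $K\langle e^\beta\rangle$ is admissible by Lemma \ref{adjoin}. Applying Lemma \ref{reg} in this field, we see that $h_{i+1}+\sigma_{i+1}e^\beta$ is an $i$-interpolant. So there are arbitrarily long finite chains of interpolants. By saturation there is an infinite chain:
$$\beta_i=h_{i+1}+\sigma_{i+1}U_{i+1},\qquad U_i=e^{\beta_i}\qquad(i\ge1).$$
Each $K\langle U_i\rangle$ is admissible, and $U_{i+1}\pe\beta_i\asymp\log|U_i|$ on $\Gamma$.

\emph{Step 4: the whole chain is regular.} An exponent $\gamma$ as in Lemma \ref{adjoin} can be written
$$\gamma=\gamma_0+\sum_{i>j}q_iU_i,\qquad\gamma_0=b+q_jU_j,\qquad b\in K,\quad b\pe\lambda,\quad q_j\neq0 .$$
Since $U_j$ has a new valuation, $\gamma_0\se U_j$. We may assume $\gamma_0>0$ in $K\langle U_j\rangle$. By Lemma \ref{reg}, $\gamma_0$ is regular and $\Rea\gamma_0\ge|\gamma_0|^{1/2}$, which dominates the $U_i$ with $i>j$. So $\Rea\gamma$ is positive infinite.

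If $U_j$ is slow, so are the later $U_i$, and their imaginary parts are $O_*$. Otherwise let $k\ge1$ be the least integer with $U_j\se L_k$. Then $\Ima\gamma_0\ge|\gamma_0|w_k/4$. For $i>j$ we have $U_i\pe L_k$, so $|\Ima U_i|\le2|U_i|w_k\prec\Ima\gamma_0$. In both cases $\gamma$ is regular.

Lemma \ref{adjoin} gives an admissible field containing all the $U_i$, hence all the $\beta_i$. It is therefore logarithmic, and Lemma \ref{fullfield} ends the proof.
\end{proof}

There are $\kappa_0$ pairs $(z_0,a)$. By transfinite induction we obtain one full field $K$, with $\HH=\HH(K)$, such that
\begin{equation}\label{dense}
\begin{array}{c}\text{for every real $z\in\Omega$, every number subexponential at $z$}\\ \text{is exponentially close to $\HH(z)$.}\end{array}
\end{equation}
We fix this field from now on.

\subsection{Comparison of two values of the parameter}

Let $\PP_n$ consist of the real, limited, holomorphic functions $f(x,z)$, defined for $z$ near $\Omega$ and $x$ in some polydisc of standard radius, with the following property. There are $F\in\GG_{n+m}$ and $y\in\mm_K^m$ such that
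$$f(x,z)-F(x,y(z),1/z)\quad\text{is negligible for }z\in\Gamma .$$
We identify two such functions if they agree on a smaller polydisc. Put $\bar f=F(x,0,0)$. By (P1), $f(x,z)-\bar f(x)$ is infinitesimal for all $z\in\Omega$. The ring $\PP_0$ is the valuation ring of $\HH$.

\begin{lem}
$\PP$ is a Weierstrass system.
\end{lem}

\begin{proof}
The operations of (W1) and (W2) can be performed on fixed polydiscs with $z$ as a holomorphic parameter. They are Lipschitz for the sup norm. Hence on $\Gamma$ they agree with the same operations in $\GG$, up to negligible errors.

For (W3), apply Lemma \ref{prep} to $F(x,y)$. If it vanishes identically, then $f=0$ by (P2). Otherwise $F(x,y)=F_\alpha(y)G(x,y')$ with $\bar G(x,0)\not\equiv0$. By Cauchy's formula, $F_\alpha(y)$ is the class of the Taylor coefficient $f_\alpha$, which thus belongs to $\HH$. The quotient $f/f_\alpha$ has exponential type and boundary values $G(x,y')$. It is limited by (P1), so it belongs to $\PP_n$.
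\end{proof}

For each real $z\in\Omega$, the system $\PP$ acts on ${}^*\R$ by $x\mapsto f(x,z)$. The field $\HH(z)$ is stable under this action, hence henselian. Its value group is divisible by (A2). So it is closed.

\begin{prop}\label{transfer}
Let $z_1,z_2\in\Omega$ be real and $h\in\HH^n$. A formula holds at $h(z_1)$ in ${}^*\RR_{z_1}$ if and only if it holds at $h(z_2)$ in ${}^*\RR_{z_2}$. Moreover a point of ${}^*\R\setminus\HH(z_1)$ is never a boundary point of a set defined in ${}^*\RR_{z_1}$ without parameters.
\end{prop}

\begin{proof}
Consider the isomorphisms $\sigma:K_1\to K_2$ which extend $h(z_1)\mapsto h(z_2)$ and commute with the two actions of $\PP$. Here $K_i\subset{}^*\R$ is obtained from $\HH(z_i)$ by finitely many extensions as in Lemma \ref{ext}. We show that these isomorphisms form a back-and-forth system.

\emph{They preserve the basic functions.} Let $(x,\kappa,t)$ be a point of a box as in (\ref{prim}), with coordinates in $K_1$. By (\ref{dense}) it can be written
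$$(x_0,\kappa_1,t_0)(z_1)+(x',\kappa',t'/z_1),$$
where $x_0,\kappa_1,t_0$ are limited elements of $\HH$, $t_0\ge0$, and $x',\kappa',t'$ are infinitesimal. Since $K$ is full, $e^{-\lambda t_0}\in\HH$. By (\ref{inside}) its modulus is at most $1+o(1)$ on $\Omega$. So the function
$$f(x',\kappa',t',z)=S\big(x_0(z)+x',\ (\kappa_1(z)+\kappa')/z,\ z\,t_0(z)+t'\big)$$
is defined and limited for $z\in\Omega$ and $(x',\kappa',t')$ in a small standard polydisc. By Lemma \ref{gevrey} its components belong to $\PP$. Hence $K_1$ is stable under (\ref{prim}), and $\sigma$ commutes with this function. Restricted analytic functions are treated in the same way.

\emph{They can be extended.} Let $u\notin K_1$. We claim that the cut of $u$ in $K_1$ is determined by at most $2^{\aleph_0}$ inequalities.

Call two nonzero numbers equivalent if the logarithm of the modulus of their ratio is $\prec z_1$. The classes met by $\HH(z_1)$ are those of the $e^{tz_1}$, $t\in\R$. So by Lemma \ref{ext}, $K_1$ has a set $\mathcal C$ of positive representatives with $|\mathcal C|\le2^{\aleph_0}$. For each class containing some $u-k$ with $k\in K_1$, choose one such $k$, and let $\mathcal D$ be the set of these choices. Only the smallest of these classes can fail to meet $K_1$, so $|\mathcal D|\le2^{\aleph_0}$.

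Now let $k_0\in K_1$, say $k_0<u$. If $u-k_0$ is equivalent to an element of $K_1$, then (\ref{dense}) gives $k\in\mathcal D$ with $u-k$ in a smaller class. For $c\in\mathcal C$ in an intermediate class, $k_0<k-c<u$. Otherwise take $k\in\mathcal D$ with $u-k$ equivalent to $u-k_0$. Either $k=k_0$, or $k-k_0$ lies in a smaller class, and then $k_0<k+c<u$ for $c\in\mathcal C$ in an intermediate class. The case $k_0>u$ is symmetric. So the numbers $k$ and $k\pm c$ determine the cut, which proves the claim.

By saturation, the image of the cut under $\sigma$ contains a whole interval of ${}^*\R$. Either $u$ satisfies condition (a) of Lemma \ref{ext}, or some $|u-k|$ satisfies (b). The relations $\prec$ are determined by the cut. So $\sigma$ extends, and sends $u$ to any chosen point of the image cut. The same holds for $\sigma^{-1}$.

This proves the first assertion. For the second, take $z_2=z_1$ and $\sigma=\mathrm{id}$. All the points of an interval around $u$ then satisfy the same formulas as $u$.
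\end{proof}

\subsection{End of the proof of Theorem \ref{tame}}

Any two infinite numbers $z_1\le z_2$ lie in $\Omega$ if we take $\omega=z_1$. By Proposition \ref{transfer} a sentence has the same truth value at both. So it is eventually true or eventually false.

Let the graph of $f(\lambda)$ be a tame family. By the same proposition $f(\omega)=h(\omega)$ for some $h\in\HH$, and then $f(z)=h(z)$ for all real $z\in\Omega$. By transfer, $f$ extends holomorphically to some $\Omega_R$. If $f\ne0$, then $|h|=e^\beta$ in $K$ with $\beta\pe\lambda$. So $\log|f(z)|/z$ is limited for all infinite $z$, which gives the two bounds. These germs form a field, and it is stable under differentiation because slabs are tame. This proves part 2.

Let a formula without parameters define $Y_\lambda\subset\R$. The set $Y_\lambda$ is globally subanalytic, so it has a finite number $j(\lambda)$ of boundary points. By Proposition \ref{transfer}, each boundary point of $Y_\omega$ is the value at $\omega$ of an analytic function which is a boundary point of $Y_z$ for all $z\in[\omega/2,\omega]$. This holds for every infinite $\omega$, hence for all real $\lambda\ge\lambda_0$, for some $\lambda_0\ge2$.

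These $j(\lambda)$ analytic functions are distinct. So they take distinct values at some $\lambda'\in[\lambda/2,2\lambda/3]$, and $j(\lambda)\le j(\lambda')$. By iteration $j$ is bounded by its supremum on $[1,\lambda_0]$, which is finite.

Thus in a model of $\mathsf T$ every subset of the line defined without parameters is a finite union of points and intervals. The theory $\mathsf T$ has definable Skolem functions, since the usual ones are given by the same formulas in all the o-minimal structures $\RR_\lambda$. So the definable elements form an elementary substructure, and this substructure is o-minimal. By \cite{KPS}, every model of $\mathsf T$ is o-minimal. \qed

\section{Stratification of the sphere and of the cut locus}

\subsection{The minimizers form a tame family}

Let $\eps=1/\lambda$. Along a normal geodesic put $\mathsf p=\eps^2p\in T^*\R^n$ and $\rho=\eps P_3(p)$. In the time $s=\lambda t$, equations (\ref{pend}) and the adjoint equation become
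\begin{equation}\label{resc}
\begin{gathered}
\theta'=\rho,\qquad\rho'=P_4(\mathsf p)\cos\theta+P_5(\mathsf p)\sin\theta,\\
\mathsf p'=\eps\,(\cos\theta\,\vec P_1+\sin\theta\,\vec P_2)(\mathsf p).
\end{gathered}
\end{equation}
We regard this as an analytic system in the independent variables $(\theta,\rho,\mathsf p)$.

For $\eps=0$ it is a family of planar Hamiltonian systems. Near a saddle, the analytic Morse lemma with parameters gives coordinates $(u,v)$ in which the energy is $uv$ plus a function of $\mathsf p$. The vector field is then a positive multiple of $u\partial_u-v\partial_v$. After division by this factor, (\ref{resc}) has the form (\ref{slow}), where $w$ consists of $\mathsf p$ and of the elapsed length.

\begin{lem}\label{exp}
For each $C$ there is a tame family $\mathcal X$ of triples $(p,\ell,q)$, where $q$ is the end-point of the normal geodesic with initial covector $p$ and length $\ell\le r_0$. Its fibre $\mathcal X_\lambda$ contains all the minimizers with $q\notin\Ab$ and $\lambda/C\le\nu\le C\lambda$.
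\end{lem}

\begin{proof}
For these minimizers $(\theta,\rho,\mathsf p)$ stays in a compact set. Split them as in Proposition \ref{pieces}. An arc of length at most $K/N$ has bounded duration in the time $s$, since $N+1/\ell\ge\lambda/C$. Its ends are related by a restricted analytic function of the initial data, the duration and $\eps$.

If there is a longer arc, then $N\asymp\lambda$, and the arc stays close to a fixed compact set of saddles. Cover this set by finitely many of the above charts, and then choose $\delta$ in Proposition \ref{pieces} small enough. The arc splits into a bounded number of sub-arcs, each lying in the range of validity of one passage map. The ends of each sub-arc are related by a function (\ref{prim}) with $\kappa=1$.

Conversely, each of these relations defines a true arc of (\ref{resc}). The existence of a chain of such relations, of bounded length, is expressed by one formula.
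\end{proof}

Let $\mathcal M$ be the set of the $(p,\ell,q,\lambda)$ where $(p,\ell)$ is a minimizer ending at $q\in B\setminus\Ab$ and $\lambda$ is its scale.

We recall that the covectors of the minimizers to $q_j$ stay bounded when $q_j\to q\notin\Ab$. Otherwise their normalizations would converge, along a subsequence, to an abnormal covector of a minimizer to $q$. So every sequence of such minimizers has a subsequence converging to a minimizer to $q$, together with its covectors.

\begin{prop}
$\mathcal M$ is a tame family.
\end{prop}

\begin{proof}
Apply Lemma \ref{exp} with $C=2C_0$. Let $\mathcal Y$ be the set of the $(p,\ell,q,\lambda)\in\mathcal X$ such that $\lambda=\nu(p,\ell)$, $q\notin\Ab$, and no element of $\mathcal X_\lambda$ reaches $q$ with a smaller length. It is a tame family which contains $\mathcal M$. Since $d$ is continuous, $\mathcal M$ is closed in $\mathcal Y$.

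It is also open in $\mathcal Y$. Indeed, let $(p_j,\ell_j,q_j,\lambda_j)\in\mathcal Y$ tend to a point of $\mathcal M$. By the remark above and Proposition \ref{compare}, for large $j$ the minimizers to $q_j$ have scales between $\lambda_j/C$ and $C\lambda_j$. So they belong to $\mathcal X_{\lambda_j}$, and $\ell_j=d(q_j)$.

Thus $\mathcal M$ is a union of components of $\mathcal Y$, and Corollary \ref{comp} applies.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{main2}}

We may assume that all the above holds in a ball of radius $2r_0$. For $q\in B\setminus\Ab$, let $\Lambda(q)$ be the largest scale of a minimizer to $q$. By Proposition \ref{compare} and the convergence of minimizers, $\Lambda$ lies between $\Lambda(q)/2C_0$ and $2\Lambda(q)$ near $q$.

Call a set $X\subset B\setminus\Ab$ \emph{tame} if $\widetilde X=\{(q,\Lambda(q)):q\in X\}$ is a tame family. Tame sets are locally subanalytic in $B\setminus\Ab$. By Corollary \ref{comp} they have finitely many components, which are tame.

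A fixed slab of $\mathcal M$ contains all the minimizers to the points near $q$. So any first-order property of the germs at $q$ of tame sets, of $d$ and of the minimizers defines a tame set. In particular the tame sets form a Boolean algebra, stable under closure in $B\setminus\Ab$. It contains:
\begin{itemize}
\item the sets $\{q:(q,d(q))\in Z\}$ with $Z$ subanalytic;
\item the set of points with a given number of minimizers (by o-minimality only finitely many numbers occur, infinity included);
\item the cut locus, since a minimizer which is not abnormal can only be prolonged as the same normal geodesic;
\item for each tame $X$, the set $\operatorname{Reg}_mX$ of points near which $X$ is an $m$-dimensional $C^k$ submanifold on which $d$ is $C^k$.
\end{itemize}

\paragraph{Outside the abnormal set}
We stratify $B\setminus\Ab$ by descending induction on $m$. Suppose that the strata of dimension greater than $m$ are constructed, and that their complement $X_m$ is closed, tame and of dimension at most $m$. Consider the prescribed tame sets and the closures of the strata already constructed. Remove from $\operatorname{Reg}_mX_m$ the boundaries in $X_m$ of the traces of all these sets. The components of what is left are the strata of dimension $m$. Their complement in $X_m$ is closed and tame. It has dimension less than $m$, because all these sets are locally subanalytic. This proves (i).

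If a stratum $X$ has dimension one, the fibres of $\widetilde X$ are finite for large $\lambda$. Its cells are then definable points, and Theorem \ref{main2} follows from Theorem \ref{tame}.

\paragraph{On the abnormal set}
For a tame $X$, the set $\overline X\cap\Ab$ has finitely many components. Indeed, its points are limits of points of $X$ along which $\Lambda$ either is bounded or tends to infinity.

Those of the first kind form the projection of the tame family $\overline{\widetilde X}\cap(\Ab\times\R)$, which has finitely many components. For those of the second kind, note that every limit of points with $\Lambda\to\infty$ lies in $\Ab$. These limits form the union, over the families $\widetilde X^j$ of Corollary \ref{comp}, of the sets
$$\bigcap_m\overline{\{q:(q,\lambda)\in\widetilde X^j\text{ for some }\lambda\ge m\}} .$$
Each of these is a decreasing intersection of connected compact sets, so it is connected.

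The set $\Ab\cap S(0,r)$ is compact, subanalytic and of dimension at most one. So is $\Ab$ itself in case (iii). Such a set is a finite graph, and a subset of it with finitely many components is a finite union of points and arcs. We can therefore subdivide it into points and analytic arcs, compatibly with the $Z_j$ and with the closures of the strata already constructed, and so that $d$ is analytic on each arc. A point of $\Ab$ has a single minimizer and is not a cut point, by Lemma \ref{shadow}.

Adding these strata to those of $S(0,r)\setminus\Ab$, or of $B\setminus\Ab$, proves (ii) and (iii). \qed

\section{Conclusion}

In rank 2 and step at most 3, abnormal minimizers make the small spheres transcendental, but they create no oscillation. The geometric reason is that a minimizer passes a bounded number of times near the saddle of the pendulum, and that one frequency controls all the minimizers to a given point. The analytic reason is that the passage maps are Gevrey series in $1/\lambda$ and exponentials on the boundary of a domain of uniqueness.

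The tame families give a class with parameters of the kind asked for in \cite{BT}. It is stable under every first-order construction which preserves the order of magnitude of $\lambda$. We have not proved that $(\R,+,\cdot,d|_B)$ is itself o-minimal, which would require comparing frequencies of unrelated sizes. Nor have we obtained the Whitney conditions along $\Ab$, or the frontier condition along $\Ab$ for the whole ball when $\Ab$ is a surface. These questions remain to be settled, as does the tangential case of \cite{BT}, where (H) fails.

\begin{thebibliography}{99}

\bibitem{Ag} A. Agrachev, Compactness for sub-Riemannian length-minimizers and subanalyticity, \emph{Rend. Sem. Mat. Univ. Politec. Torino} 56 (1998), 1--12.

\bibitem{Ag2} A. Agrachev, Some open problems, in \emph{Geometric control theory and sub-Riemannian geometry}, Springer, 2014, 1--13.

\bibitem{ABB} A. Agrachev, D. Barilari, U. Boscain, \emph{A comprehensive introduction to sub-Riemannian geometry}, Cambridge Univ. Press, 2020.

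\bibitem{ABCK} A. Agrachev, B. Bonnard, M. Chyba, I. Kupka, Sub-Riemannian sphere in Martinet flat case, \emph{ESAIM COCV} 2 (1997), 377--448.

\bibitem{AG} A. Agrachev, J.-P. Gauthier, On the subanalyticity of Carnot--Carath\'eodory distances, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 18 (2001).

\bibitem{AS} A. Agrachev, A. Sarychev, Sub-Riemannian metrics: minimality of abnormal geodesics versus subanalyticity, \emph{ESAIM COCV} 4 (1999).

\bibitem{ArS} A. Ardentov, Yu. Sachkov, Maxwell strata and cut locus in the sub-Riemannian problem on the Engel group, \emph{Regul. Chaotic Dyn.} 22 (2017).

\bibitem{BLT} B. Bonnard, G. Launay, E. Tr\'elat, The transcendence needed to compute the sphere and wave front in Martinet sub-Riemannian geometry, \emph{J. Math. Sci.} 103 (2001).

\bibitem{BT} B. Bonnard, E. Tr\'elat, On the role of abnormal minimizers in sub-Riemannian geometry, \emph{Ann. Fac. Sci. Toulouse Math.} 10 (2001); arXiv:math/0607426.

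\bibitem{CL} R. Cluckers, L. Lipshitz, Fields with analytic structure, \emph{J. Eur. Math. Soc.} 13 (2011).

\bibitem{DD} J. Denef, L. van den Dries, $p$-adic and real subanalytic sets, \emph{Ann. of Math.} 128 (1988), 79--138.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem{DMM} L. van den Dries, A. Macintyre, D. Marker, The elementary theory of restricted analytic fields with exponentiation, \emph{Ann. of Math.} 140 (1994), 183--205.

\bibitem{DS} L. van den Dries, P. Speissegger, The field of reals with multisummable series and the exponential function, \emph{Proc. London Math. Soc.} 81 (2000).

\bibitem{GKS} Z. Galal, T. Kaiser, P. Speissegger, Ilyashenko algebras based on transserial asymptotic expansions, arXiv:1806.01732.

\bibitem{HL} E. Hakavuori, E. Le Donne, Non-minimality of corners in subriemannian geometry, \emph{Invent. Math.} 206 (2016).

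\bibitem{HK} Y. Halevi, I. Kaplan, Saturated models for the working model theorist, arXiv:2112.02774.

\bibitem{Il} Yu. Il'yashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.

\bibitem{KPS} J. Knight, A. Pillay, C. Steinhorn, Definable sets in ordered structures II, \emph{Trans. Amer. Math. Soc.} 295 (1986).

\bibitem{Ko} P. Koosis, \emph{The logarithmic integral I}, Cambridge Univ. Press, 1988.

\bibitem{LS} W. Liu, H. Sussmann, Shortest paths for sub-Riemannian metrics on rank-two distributions, \emph{Mem. Amer. Math. Soc.} 118 (1995).

\bibitem{Ne} A. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} 48 (1984).

\bibitem{OAI} OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, 2026, github.com/openai/math.

\bibitem{RR} L. Rizzi, G. Rovelli, Topology and regularity of small sub-Riemannian balls under an index condition, arXiv:2610.38962.

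\bibitem{Sh} L. Shilnikov, On a Poincar\'e--Birkhoff problem, \emph{Math. USSR Sbornik} 3 (1967).

\bibitem{Tr} E. Tr\'elat, Non-subanalyticity of sub-Riemannian Martinet spheres, \emph{C. R. Acad. Sci. Paris} 332 (2001).

\end{thebibliography}

\end{document}
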